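\documentclass[reqno]{amsproc}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem*{thma}{Theorem A}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\E{\mathbb{E}}
\newcommand\cP{\mathcal{P}}
\newcommand\cG{\mathcal{G}}
\newcommand\cS{\mathcal{S}}
\newcommand\cE{\mathcal{E}}
\newcommand\wh{\widehat}

\begin{document}

\title[Schmidt's bound for every planar convex body]
{Moduli of smoothness and irregularities of distribution: Schmidt's bound for every planar convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11K38, 42B10, 52A10}
\keywords{Discrepancy, convex bodies, moduli of smoothness, Riesz products}

\begin{abstract}
For every planar convex body $C$ and every set of $N$ points on the torus, we find a homothetic copy of $C$ with discrepancy at least $c\log(N|C|)$, where $c>0$ is absolute. This raises Beck's lower bound $(\log N)^{1/2}$ to the order in Schmidt's theorem for rectangles, and it is sharp for squares. Two-sided estimates between moduli of smoothness and Fourier transforms reduce the problem to polygons with polylogarithmically many sides. These are treated by a Riesz product whose factors are attached to different vertices.
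\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the error made in measuring the homothetic copies of a convex body by counting points. We start from the classical case of axis-parallel rectangles. Roth \cite{Ro} showed that any $N$ points in the unit square have discrepancy at least $c(\log N)^{1/2}$ with respect to such rectangles. Schmidt \cite{Sc} obtained the optimal order $\log N$. Hal\'asz \cite{Ha} gave another proof, by Riesz products, and the same bound holds for axis-parallel squares \cite{Ha,Ru}.

Let $\cP$ be a set of $N$ points of $\T^2=\R^2/\mathbb Z^2$, repetitions being allowed. We regard it as a periodic set of density $\rho=N$ in $\R^2$. For a convex body $C\subset\R^2$ of area $|C|$, put
\begin{equation}\label{defD}
D(\cP,C)=\sup_{z\in\R^2,\ 0<\lambda\le1}
\Bigl|\#\bigl(\cP\cap(z+\lambda C)\bigr)-\rho\lambda^2|C|\Bigr|.
\end{equation}
Rotations are not permitted. Beck \cite{Be} extended Roth's theorem to this setting.

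\begin{thma}
For every planar convex body $C$ there is $c(C)>0$ such that every $N$-point set in $\T^2$ has discrepancy at least $c(C)(\log N)^{1/2}$ with respect to the homothetic and reflected homothetic copies of $C$.
\end{thma}

Whether Schmidt's theorem extends in the same way, that is, whether $(\log N)^{1/2}$ can be replaced by $\log N$, is a question going back to Beck; see \cite{Be,BC,ABC} for this circle of problems. Larger lower bounds are known for bodies that are poorly approximable by polygons \cite{Be}, and under conditions on the boundary or on the chords \cite{BT}. For arbitrary $C$ we know of no improvement of Theorem~A in the literature.

Our aim is to answer the question. We prove that
\begin{equation}\label{main}
D(\cP,C)\ge c\log(N|C|)
\end{equation}
for all $\cP$ and $C$, with an absolute constant $c>0$. Reflections are not needed.

The starting point is the method of Gorbachev and Tikhonov \cite{GT}. A modulus of smoothness is compared from both sides with a weighted integral of the Fourier transform, and a monotonicity condition is used to localize the comparison. Write $\wh f(\xi)=\int f(z)e^{i\xi\cdot z}\,dz$ and $\omega_2(f,\delta)_p=\sup_{|t|\le\delta}\|\Delta_t^2f\|_p$. We need the following relations for $f\in L^1(\R)\cap L^2(\R)$ (see \cite[(1.3), (4.1)]{GT} and also \cite{BP}):
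\begin{equation}\label{GT}
|\wh f(\tau)|\lesssim\omega_2\Bigl(f,\frac1{|\tau|}\Bigr)_1,\qquad
\omega_2(f,\delta)_2^2\asymp\int_\R\min(1,\delta|\tau|)^4|\wh f(\tau)|^2\,d\tau .
\end{equation}
They are applied to the chord function of $C$, whose concavity takes the place of monotonicity.

The argument has three parts. First, \eqref{GT} gives a weighted bound for the spectrum of $\cP$. It shows that a body of small discrepancy is very close to a polygon with polylogarithmically many sides, and it controls the low frequencies. Second, we construct a Riesz product for such polygons. The number of sides may grow with $N$, and no single corner need be visible on a long range of scales. We therefore use different vertices at different scales, and show that convexity and averaging over dilations prevent the resulting cross terms from resonating with the sides in between. Third, a counting argument supplies a number of usable scales proportional to $\log N$.

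These steps occupy Sections 2, 3 and 4, and \eqref{main} is Theorem~\ref{t3}. Section~5 discusses sharpness.

We add that Section~2 is close to known results, as indicated there. The Riesz product descends from that of Hal\'asz, and its trigonometric form from Temlyakov's \cite{Te}. The new ingredients are Lemma~\ref{l-terms}\,(B) and the selection of scales. For mean square discrepancy and for higher dimensions, see \cite{Mo,Dr,Ka,Ber,BBM}.

\subsection*{Notation}
All constants in $\lesssim$, $\asymp$ and $O(\cdot)$ are absolute. From now on $\cP$ may be periodic with respect to any lattice, and $\rho$ is its density. The quantity \eqref{defD} is then invariant under affine maps applied to both $\cP$ and $C$. It is at least $1$, as small copies of $C$ show. Let $\E$ be the mean over a period, and put
\[
\nu=\sum_{p\in\cP}\delta_{-p},\qquad \mu=\nu-\rho\,dz,\qquad
\wh\mu(\xi)=\E\bigl[\mu\,e^{i\xi\cdot z}\bigr],
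\]
where $\xi$ runs over the dual lattice. Then $\wh\mu(0)=0$, and $|\mu*1_{\lambda C}|\le D(\cP,C)$ for $0<\lambda\le1$.

\section{Spectral estimates via moduli of smoothness}

A \emph{cap} of $C$ is its intersection with a closed half-plane. For $\xi\ne0$, let $V(\xi)$ be the sum of the areas of the two caps on which $\xi\cdot z$ is within $1$ of its minimum and of its maximum over $C$, respectively.

\begin{theorem}\label{t1}
Let $C$ be a convex body and $D=D(\cP,C)$.

\textup{(A)} We have $\sum_{\xi\ne0}V(\xi)^2|\wh\mu(\xi)|^2\lesssim D^2$.

\textup{(B)} If $\rho|C|\ge1$, then $C$ contains a convex polygon $\Pi$ with $O(D^2)$ sides such that $|C\setminus\Pi|\lesssim D^2/\rho$.
\end{theorem}

\begin{remark*}
Part (A) is an affine invariant form of an estimate of Brandolini and Travaglini \cite{BT}, who also argue with the second modulus of smoothness. Part (B) is a version of Beck's bound in terms of inscribed polygons \cite{Be}. We include proofs because we need absolute constants.
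\end{remark*}

\begin{proof}[Proof of \textup{(A)}]
Fix $\xi\ne0$, and translate $C$ so that $\xi\cdot z$ ranges over $[0,H]$. Let $A$ be the density of the image of $1_C\,dz$ under $z\mapsto\xi\cdot z$. It is concave on $[0,H]$ and vanishes elsewhere, and $\wh A(\tau)=\wh{1_C}(\tau\xi)$. Put
\[
U(\delta)=\int_0^\delta A+\int_{H-\delta}^HA,
\]
so that $V(\xi)=U(1)$. Concavity gives, for $t\ge1$,
\begin{equation}\label{U}
U(t\delta)\le t^2U(\delta)\quad(\delta>0),\qquad
U(\delta/t)\le 2U(\delta)/t\quad(0<\delta\le H).
\end{equation}

The function $\Delta_t^2A$, $t>0$, has integral zero, and it is nonpositive at $y$ when $[y,y+2t]\subset[0,H]$. Hence $\|\Delta_t^2A\|_1\le2U(2t)$, and \eqref{GT} gives $|\wh A(\tau)|\lesssim U(1/|\tau|)$. On the other hand, $\Delta_\delta^2A(y)$ equals $A(y+2\delta)$ for $y<-\delta$ and $A(y)$ for $y>H-\delta$. By \eqref{GT} and the Cauchy--Schwarz inequality,
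\[
\int_\R\min(1,\delta|\tau|)^4|\wh A(\tau)|^2\,d\tau
\asymp\omega_2(A,\delta)_2^2\gtrsim U(\delta)^2/\delta .
\]
Let $\delta\le H$ and $K\ge1$. By \eqref{U} and the pointwise bound, the ranges $|\tau|\le1/(K\delta)$ and $|\tau|\ge K/\delta$ contribute $O(U(\delta)^2/(K\delta))$ to this integral. Fix $K$ so large that they contribute less than half of it. If $H\ge K$, the choice $\delta=K$ yields
\[
\int_{K^{-2}}^1|\wh A(\tau)|^2\,d\tau\gtrsim V(\xi)^2.
\]
If $H<K$, then $|\wh A(\tau)|\ge|C|/2$ for $|\tau|\le1/K$. In both cases
\[
\int_0^1|\wh{1_{\lambda C}}(\xi)|^2\,d\lambda
=\int_0^1\lambda^4|\wh A(\lambda)|^2\,d\lambda\gtrsim V(\xi)^2 .
\]
Parseval's identity for $\mu*1_{\lambda C}$, integrated in $\lambda$, completes the proof.
\end{proof}

For part (B), and again in Section 3, we need a geometric lemma.

\begin{lemma}\label{l-caps}
Let $\xi\neq0$ and $t\ge1$. Suppose that some caps of $C$ have disjoint interiors and that $\xi\cdot z$ varies by at most $t$ on each of them. Then their total area is $O(t^2V(\xi))$.
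\end{lemma}

\begin{proof}
By \eqref{U}, $V(\xi/t)\le t^2V(\xi)$, so we may take $t=1$. Choose area-preserving coordinates with $y=\xi\cdot z$. Then
\[
C=\{0\le y\le H,\ \phi_-(y)\le x\le\phi_+(y)\},\qquad A=\phi_+-\phi_-,
\]
where $\phi_+$ and $-\phi_-$ are concave. The caps that meet $\{y\le1\}\cup\{y\ge H-1\}$ have total area at most $U(2)\le4V(\xi)$.

Each remaining cap lies between one of the graphs $\phi_\pm$ and its chord, over an open interval $I\subset(1,H-1)$ of length at most $1$. Its area is at most the variation of $\phi_\pm'$ on $I$. Intervals belonging to the same graph are disjoint. So these caps have total area at most the variation of $A'$ on $(1,H-1)$, which is at most $A(1)+A(H-1)\le2V(\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}\,\textup{(B)}]
We use the Cassels--Montgomery argument \cite{Mo}. Let $\varepsilon=c_1/\rho$ with a small absolute $c_1$. Going once around $\partial C$, cut off consecutive caps $K_1,\dots,K_q$ of area $\varepsilon$, until the cap over the remaining arc has area at most $\varepsilon$. The chords bound a polygon $\Pi$ with at most $q+1$ sides, and $|C\setminus\Pi|\le(q+1)\varepsilon$. It suffices to show that $q\lesssim D^2$.

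Let $R_j$ be the set of $\xi$ such that $\xi\cdot z$ varies by at most $1$ on $K_j$. By John's theorem, $K_j$ lies in a parallelogram of area $O(\varepsilon)$. Thus $R_j$ contains a parallelogram centred at $0$ of area $\gtrsim1/\varepsilon$. The corresponding Fej\'er kernel $\Phi$ satisfies
\[
\Phi\ge0,\qquad\int\Phi=1,\qquad\operatorname{supp}\wh\Phi\subset R_j,\qquad\int\Phi^2\gtrsim1/\varepsilon.
\]
Since $(\nu*\Phi)^2\ge\nu*\Phi^2$, for small $c_1$ we get
\[
\sum_{\xi\in R_j}|\wh\mu(\xi)|^2\ge\E(\nu*\Phi)^2-\rho^2\ge\rho\int\Phi^2-\rho^2\ge\rho^2 .
\]
Let $q(\xi)$ be the number of $j$ with $\xi\in R_j$. Lemma~\ref{l-caps} gives $q(\xi)\le q(\xi)^2\lesssim\rho^2V(\xi)^2$. Summing over $j$ and applying (A), we obtain $q\rho^2\lesssim\rho^2D^2$.
\end{proof}

\section{Discrepancy via Riesz products. The case of polygons}

In this section $L$ is a large number. The convex polygon $\Pi$ has at most $L^3$ sides, one of them horizontal and at the bottom, and
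\[
B(0,1)\subset\Pi\subset B(0,5).
\]
The slope of a side $e$ is denoted by $\sigma_e$. A nonvertical side is \emph{lower} or \emph{upper} according as $\Pi$ lies above or below its line. If $|\sigma_e|\le1/20$, then $y\le-1/2$ on $e$ in the first case, and $y\ge1/2$ in the second.

For an integer $s$, the lower sides with $|\sigma_e|\le4^{-s}$ form an arc, called the \emph{$s$-th flat arc}. Let $v_s=(x_s,y_s)$ be its right endpoint and $w_s$ its horizontal width. Put $\kappa=(c_0/\rho)^{1/2}$, where the absolute constant $c_0$ is fixed in Lemma~\ref{l-blocks}.

\begin{theorem}\label{t2}
Let $L$ exceed a suitable absolute constant. Let $\cG$ be a finite set of integers such that, for all $s\in\cG$ and all $a<b$ in $\cG$,
\begin{enumerate}
\item[(G1)] $4^{-s}\le L^{-18}$ and $2^s\kappa\le L^{-18}w_s$;
\item[(G2)] no side satisfies $L^{-18}4^{-s}\le|\sigma_e|\le L^{18}4^{-s}$;
\item[(G3)] $w_a\le2^{(b-a)/2}w_b$.
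\end{enumerate}
Then $D(\cP,\Pi)\gtrsim\min(L,\#\cG)$.
\end{theorem}

\begin{remark*}
Conditions (G1) and (G2) say that, viewed through a $2^s\kappa\times2^{-s}\kappa$ window at $v_s$, the polygon looks like a quadrant. The vertex may change with $s$, and there may be long sides between these vertices.
\end{remark*}

We write $D=D(\cP,\Pi)$ and may assume that $D\le L$.

\subsection{Frequency blocks}
Put $n=\lceil2\log_2L\rceil$ and $R=L^{15}$. For $s\in\cG$ and $0\le i,j\le n$, let
\[
\ell_s=2^{s+i}\kappa,\qquad h_s=2^{-s+j}\kappa,\qquad\alpha_s=h_s/\ell_s .
\]
The dependence on $i,j$ is suppressed. By (G1) and (G2),
\begin{equation}\label{margin}
\alpha_s\le1/R,\qquad\ell_s\le w_s/R,\qquad
|\sigma_e|\notin[\alpha_s/R,R\alpha_s]\ \text{ for all }e .
\end{equation}
The $s$-th flat arc consists exactly of the lower sides with $|\sigma_e|<\alpha_s/R$.

Fix an even smooth function $0\le\varphi\le1$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put $\psi(t)=\varphi(t)-\varphi(2t)$. Let $\mu_{s,i,j}$ be the real trigonometric polynomial obtained from $\mu$ by the multiplier $\psi(\ell_s\xi_1)\psi(h_s\xi_2)$.

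\begin{lemma}\label{l-blocks}
For a suitable absolute $c_0$ and every $s\in\cG$,
\[
\sum_{0\le i,j<n}\E|\mu_{s,i,j}|\ge\rho/4.
\]
\end{lemma}

\begin{proof}
Let $\wh K(\xi)=\varphi(2^s\kappa\xi_1)\varphi(2^{-s}\kappa\xi_2)$, so that $\mu*K=\nu*K-\rho$. There is an absolute $M$ such that $|K|$ has integral at most $1/4$ outside the rectangle $|x|\le M2^s\kappa$, $|y|\le M2^{-s}\kappa$. Take $c_0=1/(16M^2)$. The translates of this rectangle by the atoms of $\nu$ cover at most a quarter of a period. Integrating over the rest, we get
\begin{equation}\label{empty}
\E|\mu*K|\ge3\rho/4-\rho/4=\rho/2 .
\end{equation}

Next we show that, for $0\le i,j\le n$ and $\xi\ne0$,
\begin{equation}\label{Vbox}
V(\xi)\gtrsim\ell_sh_s\quad\text{if}\quad|\xi_1|\le2/\ell_s,\ |\xi_2|\le2/h_s .
\end{equation}
Consider the cap of $\Pi$ given by $y-y_s\le\alpha_s(x-x_s)+h_s$. By \eqref{margin}, the lines through $v_s$ with slopes $\alpha_s/2$ and $2\alpha_s$ support $\Pi$. So the cap lies in a $3\ell_s\times3h_s$ rectangle. It contains $v_s$, the point of the flat arc with abscissa $x_s-\ell_s/2$, and the point of the segment $[v_s,0]$ with ordinate $y_s+h_s/2$. Hence its area is $\gtrsim\ell_sh_s$, and \eqref{Vbox} follows from Lemma~\ref{l-caps}.

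Since $\sum_{0\le i<n}\psi(2^it)=\varphi(t)-\varphi(2^nt)$, the difference $\mu*K-\sum_{i,j<n}\mu_{s,i,j}$ arises from $\mu$ by a bounded multiplier. This multiplier is supported in the two boxes \eqref{Vbox} with $(i,j)=(n,0)$ and $(0,n)$. By Theorem~\ref{t1}\,(A), the difference has root mean square $O(D/(2^n\kappa^2))=O(\rho/L)$. Comparison with \eqref{empty} proves the lemma.
\end{proof}

\subsection{Multipliers associated with the sides}
Fix $\chi\in C_c^\infty(0,1)$ with $\chi\ge0$ and $\int\chi=1$. Our test functions are finite sums
\[
F(z,\lambda)=\sum c_{\xi,\tau}e^{i(\xi\cdot z+\tau\lambda)},
\]
with $\xi$ in the dual lattice and $\tau\in\R$. We identify a frequency $(\xi,\tau)$ with the affine function $\zeta(z)=\xi\cdot z+\tau$. Put
\[
\langle F\rangle=\int\chi(\lambda)\,\E\bigl[(\mu*1_{\lambda\Pi})\,F(\cdot,\lambda)\bigr]\,d\lambda .
\]
For a function $m$ on a finite set $\Omega$ of frequencies, let $mF$ be the sum with coefficients $m(\zeta)c_\zeta$. Let $\|m\|_\Omega$ be the norm of $F\mapsto mF$ on the sums with frequencies in $\Omega$, in the supremum norm on $\R^3$. This norm is submultiplicative.

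If $\Lambda$ is a real linear form in $(\xi,\tau)$ and $u\in L^1(\R)$, then $\|\wh u(\Lambda)\|_\Omega\le\|u\|_1$, because the operator averages translates of $F$. This applies to $\wh\chi(t)$, $t\wh\chi(t)$ and $t\wh\chi\,'(t)$ with $t=\zeta(z)$ for a fixed $z$. It also gives the inequalities of Bernstein and Bohr:
\begin{equation}\label{bohr}
\|\Lambda\|_\Omega\lesssim\max_\Omega|\Lambda|,\qquad
\|1/\Lambda\|_\Omega\lesssim1/\min_\Omega|\Lambda| .
\end{equation}

Suppose that $\xi_2\ne0$ on the set $\Omega$ of frequencies of $F$. Then
\begin{equation}\label{pair}
\langle F\rangle=\E\bigl[\mu\,(mF)(\cdot,0)\bigr],\qquad
|\langle F\rangle|\le2\rho\,\|m\|_\Omega\|F\|_\infty,
\end{equation}
where $m(\zeta)=\int\chi(\lambda)e^{i\tau\lambda}\wh{1_{\lambda\Pi}}(\xi)\,d\lambda$. Orient $\partial\Pi$ counterclockwise, and let the side $e$ run from $e^-$ to $e^+$. Green's formula gives
\begin{equation}\label{green}
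m=\frac1{\xi_2}\sum_em_e,\qquad m_e=\int_e\wh\chi\,'(\zeta(z))\,dx .
\end{equation}
For vertical sides $m_e=0$. For the others,
\begin{equation}\label{me}
(\xi_1+\sigma_e\xi_2)\,m_e=\Delta_e:=\wh\chi(\zeta(e^+))-\wh\chi(\zeta(e^-)).
\end{equation}

\begin{lemma}\label{l-sides}
Let $\ell,h>0$ and $\alpha=h/\ell$. Suppose that on $\Omega$
\begin{equation}\label{block}
1/4\le\ell|\xi_1|\le3,\qquad1/4\le h|\xi_2|\le3 .
\end{equation}

\textup{(A)} If $|\sigma_e|\notin(\alpha/24,24\alpha)$, then $\|m_e\|_\Omega\lesssim\ell$.

\textup{(B)} If $Q\ge24$ and no side has $|\sigma_e|\in(\alpha/Q,Q\alpha)$, then
\[
\Bigl\|m-\frac1{\xi_1\xi_2}\sum_{|\sigma_e|\le\alpha}\Delta_e\Bigr\|_\Omega\lesssim\frac{L^3\ell h}{Q},
\qquad
\|m\|_\Omega\lesssim\ell h\Bigl(1+\frac{L^3}Q\Bigr).
\]

\textup{(C)} For any point $z^*=(x^*,y^*)$ on the line of $e$,
\[
\|\zeta(z^*)\,m_e\|_\Omega\lesssim\max_{(x,y)\in e}|x-x^*|.
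\]
\end{lemma}

\begin{proof}
On $\Omega$ we have $|\xi_1+\sigma_e\xi_2|\ge1/(8\ell)$ if $|\sigma_e|\le\alpha/24$, and $|\xi_1+\sigma_e\xi_2|\ge|\sigma_e|/(8h)$ if $|\sigma_e|\ge24\alpha$. Since $\|\Delta_e\|_\Omega\le2$, part (A) follows from \eqref{me} and \eqref{bohr}.

In (B), the same bounds show that a side with $|\sigma_e|\ge Q\alpha$ has $\|m_e\|_\Omega\lesssim\ell/Q$. For a side with $|\sigma_e|\le\alpha/Q$, the function
\[
m_e-\frac{\Delta_e}{\xi_1}=-\frac{\sigma_e\xi_2\Delta_e}{\xi_1(\xi_1+\sigma_e\xi_2)}
\]
has norm $O(\ell/Q)$. Summing over the sides gives the first estimate. The sides with $|\sigma_e|\le\alpha$ form at most two arcs, so $\sum\Delta_e$ telescopes to at most four terms. This gives the second estimate.

For (C), note that along a nonvertical side $e$
\[
\frac d{dx}\bigl[(x-x^*)\wh\chi(\zeta)\bigr]=\wh\chi(\zeta)+\bigl(\zeta-\zeta(z^*)\bigr)\wh\chi\,'(\zeta).
\]
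Therefore
\[
\zeta(z^*)\,m_e=\int_e\bigl(\wh\chi(\zeta)+\zeta\wh\chi\,'(\zeta)\bigr)\,dx
-\Bigl[(x-x^*)\wh\chi(\zeta)\Bigr]_{e^-}^{e^+},
\]
and the claim follows.
\end{proof}

\subsection{The terms of the Riesz product}
Fix $i,j<n$. For $s\in\cG$, let $f_s$ be obtained from $\operatorname{sgn}\mu_{s,i,j}$ by the multiplier
\[
\gamma\,\ell_sh_s\,\xi_1\xi_2\,\psi(\ell_s\xi_1)\psi(h_s\xi_2).
\]
It is a real trigonometric polynomial, and $|f_s|\le1$ for a small absolute $\gamma>0$. We attach it to the vertex $v_s$ by setting
\[
F_s(z,\lambda)=f_s(z-\lambda v_s).
\]
The frequencies of $F_s$ have the form
\begin{equation}\label{freq}
\zeta(z)=\xi\cdot(z-v_s),\qquad 1/2\le\ell_s|\xi_1|\le2,\quad1/2\le h_s|\xi_2|\le2 .
\end{equation}
Let $\cS\subset\cG$ be a set whose elements differ by at least $g$. For $a<b$ in $\cS$, put
\[
F_{a,b}=F_aF_b\prod_{s\in\cS,\ a<s<b}(1+F_s).
\]

\begin{lemma}\label{l-terms}
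\textup{(A)} For $s\in\cG$,
\[
\langle F_s\rangle=\gamma\,\ell_sh_s\,\E|\mu_{s,i,j}|+O(\rho\,\ell_sh_sL^{-12}).
\]

\textup{(B)} If $g$ exceeds a suitable absolute constant, then all frequencies of $F_{a,b}$ have $\xi_2\ne0$, and
\[
|\langle F_{a,b}\rangle|\lesssim\rho\,\ell_ah_a\,2^{-(b-a)/4}\,\|F_{a,b}\|_\infty .
\]
\end{lemma}

\begin{proof}[Proof of \textup{(A)}]
Let $\Omega$ be the set of frequencies of $F_s$, and apply Lemma~\ref{l-sides}\,(B) with $Q=R$. In the telescoping sum, the vertex $v_s$ contributes $\wh\chi(0)=1$. The other terms are $\pm\wh\chi(\zeta(u))$, where $u$ is the left endpoint of the flat arc or an endpoint of the corresponding upper arc.

By \eqref{margin} and \eqref{freq}, on $\Omega$ we have $|\zeta(u)|\gtrsim w_s/\ell_s\ge R$ in the first case, and $|\zeta(u)|\gtrsim1/h_s\ge R$ in the second. Writing $\wh\chi(t)=t\wh\chi(t)\cdot t^{-1}$ and using \eqref{bohr}, we see that these terms have norm $O(1/R)$. Hence
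\[
\|m-(\xi_1\xi_2)^{-1}\|_\Omega\lesssim\ell_sh_sL^{-12}.
\]
In \eqref{pair}, the multiplier $(\xi_1\xi_2)^{-1}$ produces $\gamma\ell_sh_s\E|\mu_{s,i,j}|$, by the definition of $f_s$.
\end{proof}

\begin{proof}[Proof of \textup{(B)}]
Below, $s$ runs over $\cS\cap[a,b]$. Let $\Omega$ be the set of frequencies of $F_{a,b}$, and put
\[
r=2^{b-a},\qquad\ell=\ell_a,\qquad h=h_b=h_a/r,\qquad\alpha=h/\ell=\alpha_a/r=r\alpha_b .
\]
Each $\zeta\in\Omega$ has the form
\begin{equation}\label{sum}
\zeta(z)=\sum_s\xi^s\cdot(z-v_s),
\end{equation}
where $\xi^s$ is zero or satisfies the bounds in \eqref{freq}, and $\xi^a,\xi^b\ne0$. Thus \eqref{block} holds for $g\ge5$. By \eqref{pair}, it suffices to prove that
\begin{equation}\label{goal}
\|m\|_\Omega\lesssim\ell h\,r^{3/4}.
\end{equation}
If $r\le L^{12}$, this follows from \eqref{margin} and Lemma~\ref{l-sides}\,(B) with $Q=R/r\ge L^3$. If $r>L^{12}$, there are at most $r^{1/4}$ sides. It is then enough to show that
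\begin{equation}\label{oneside}
\|m_e\|_\Omega\lesssim\ell\,r^{1/2}
\end{equation}
for each side $e$. By Lemma~\ref{l-sides}\,(A), we may assume that $\alpha/24<|\sigma_e|<24\alpha$. In particular, $\alpha_b<|\sigma_e|<\alpha_a$.

Let $z^*=(x^*,y_b)$ be the point where the line of $e$ meets the horizontal line through $v_b$, and put $E=|x_a-x^*|$. Note that $x_b\le x_s\le x_a$ and $y_b\le y_s\le y_a$. We claim that $E>0$, that
\begin{equation}\label{cl1}
\max_{(x,y)\in e}|x-x^*|\le3E\,w_a/w_b,
\end{equation}
and that for every $s$
\begin{equation}\label{cl2}
x_a-x_s\le E+\frac{24\alpha E}{R\alpha_s},\qquad
y_s-y_b\le24\alpha E+\frac{\alpha_sE}R .
\end{equation}
There are three cases.

\emph{A lower side of positive slope.} The side lies between $v_b$ and $v_a$. For any $(x,y)\in e$ we have $x^*\le x\le x_a$, which gives \eqref{cl1}. Moreover,
\[
E=(x_a-x)+(y-y_b)/\sigma_e,
\]
so $x_a-x\le E$ and $y-y_b\le24\alpha E$. If $v_s$ precedes $e$, the boundary between $v_s$ and $(x,y)$ has slopes at least $R\alpha_s$. Then $y_s\le y$ and $x-x_s\le24\alpha E/(R\alpha_s)$. If $v_s$ follows $e$, the boundary between the two points has slopes at most $\alpha_s/R$. Then $x_s\ge x$ and $y_s-y\le\alpha_sE/R$. Either way \eqref{cl2} holds.

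\emph{A lower side of negative slope.} The left endpoint of the $b$-th flat arc has abscissa $x_b-w_b$ and ordinate at most $y_b+w_b\alpha_b/R$. It lies on or above the line of $e$. Hence
\[
|\sigma_e|(x^*-x_b+w_b)\le w_b\alpha_b/R,
\]
and so $x^*\le x_b-w_b/2$ and $E\ge x_a-x_b+w_b/2$. Since $e$ belongs to the $a$-th flat arc, $|x-x^*|\le w_a+E$ on $e$, which gives \eqref{cl1}. Also $x_a-x_s\le E$ and $y_s-y_b\le(x_s-x_b)\alpha_s/R\le\alpha_sE/R$, which gives \eqref{cl2}.

\emph{An upper side.} Here $y-y_b\ge1$ on $e$, so $|x-x^*|\ge1/|\sigma_e|\ge R$ on $e$. As $\Pi$ has diameter at most $10$, we get $E\ge x_a-x_b$ and $|x-x^*|\le2E$ on $e$. This gives \eqref{cl1}, and \eqref{cl2} follows as in the previous case.

The claim is proved. Now evaluate \eqref{sum} at the point $(x_a,y_b)$. The horizontal term with $s=a$ and the vertical term with $s=b$ vanish. By \eqref{cl2},
\begin{align*}
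|\zeta(x_a,y_b)|
&\le2\sum_{s>a}\frac{x_a-x_s}{\ell_s}+2\sum_{s<b}\frac{y_s-y_b}{h_s}\\
&\lesssim\frac E\ell\biggl[\sum_{s>a}\Bigl(\frac\ell{\ell_s}+\frac h{Rh_s}\Bigr)
+\sum_{s<b}\Bigl(\frac h{h_s}+\frac\ell{R\ell_s}\Bigr)\biggr]
\lesssim\frac E\ell\Bigl(2^{-g}+\frac1R\Bigr).
\end{align*}
For large $g$ and $L$, it follows that on $\Omega$
\[
|\zeta(z^*)|\ge|\xi_1|E-|\zeta(x_a,y_b)|\ge E/(8\ell).
\]
Lemma~\ref{l-sides}\,(C), \eqref{bohr} and \eqref{cl1} now give $\|m_e\|_\Omega\lesssim\ell\,w_a/w_b$. By (G3), this is \eqref{oneside}.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}
Fix $i,j<n$ and $\cS$ as above, and consider
\[
F=\prod_{s\in\cS}(1+F_s)=1+\sum_{s}F_s+\sum_{a<b}F_{a,b}.
\]
We have $F\ge0$. Also $\E F(\cdot,\lambda)=1$, since all frequencies of the two sums have $\xi_2\ne0$. Hence $|\langle F\rangle|\le D$, while $\langle1\rangle=0$.

If $b$ is the $q$-th element of $\cS$ after $a$, then $b-a\ge qg$ and $\|F_{a,b}\|_\infty\le2^q$. For large $g$, we have $\sum_{q\ge1}2^{q-qg/4}\lesssim2^{-g/4}$. Since $\rho\ell_sh_s=c_02^{i+j}$ for all $s$, Lemma~\ref{l-terms} yields
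\[
\frac1\rho\sum_{s\in\cS}\E|\mu_{s,i,j}|\lesssim2^{-i-j}D+\#\cS\,\bigl(2^{-g/4}+L^{-12}\bigr).
\]
Take $g=g_0+4(i+j)$, where $g_0$ is a large integer, and apply this to each residue class of $\cG$ modulo $g$. Summing over the classes and over $i,j<n$, and using Lemma~\ref{l-blocks}, we find
\[
\#\cG\lesssim g_0D+\#\cG\,\bigl(2^{-g_0/4}+n^2L^{-12}\bigr).
\]
The implied constant does not depend on $g_0$. For $g_0$ and $L$ larger than suitable absolute constants, the last term is absorbed on the left, and $\#\cG\lesssim D$. \qed

\section{Discrepancy via Riesz products. The general case}

\begin{theorem}\label{t3}
There is an absolute constant $c>0$ such that, for every convex body $C\subset\R^2$ and every set $\cP$ of $N$ points in $\T^2$,
\[
D(\cP,C)\ge c\log(N|C|).
\]
\end{theorem}

\begin{proof}
By John's theorem, after an affine map we have $B(0,2)\subset C\subset B(0,4)$. The density becomes $2^L\asymp N|C|$. Put $D=D(\cP,C)$. Since $D\ge1$, we may assume that $L$ is large, and we may also assume that $D\le L$.

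\subsubsection*{Approximation by a polygon}
Theorem~\ref{t1}\,(B) gives a polygon $\Pi_0\subset C$ with at most $L^3$ sides and $|C\setminus\Pi_0|\lesssim L^22^{-L}$. Suppose that $z\in C$ and $(1-\delta)z\notin\Pi_0$, where $0<\delta<1$. The disc of radius $2\delta$ about $(1-\delta)z$ lies in $C$, and half of it is outside $\Pi_0$. Hence $\delta\lesssim L2^{-L/2}$, and so
\begin{equation}\label{sand1}
(1-2^{-L/3})C\subset\Pi_0\subset C .
\end{equation}

\subsubsection*{Choice of a side}
For $0\le j\le7$, let $W_j=16^j\lfloor16^{-8}L\rfloor$, and let $\cE_j$ be the set of sides of $\Pi_0$ of length at least $2^{-W_j}$. The longest side belongs to $\cE_0$. Given $j\le6$ and $e\in\cE_j$, call an integer $s\in(W_j,5W_j]$ \emph{occupied} if the line of some side in $\cE_{j+1}$ makes an angle in $(4^{-s-1},4^{-s}]$ with the line of $e$.

We claim that, for some $j\le6$ and $e\in\cE_j$, at most $\sqrt L$ integers are occupied. Suppose not. Let $q_j$ be the largest number of sides in $\cE_j$ whose lines make pairwise angles greater than $4^{-W_j}$, and fix such a family. For each member $e$, take every second occupied integer and a corresponding side. This gives at least $\sqrt L/2$ sides in $\cE_{j+1}$. They make angles at most $4^{-W_j-1}$ with $e$, and pairwise angles greater than $4^{-5W_j-2}>4^{-W_{j+1}}$.

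Sides obtained from different members make angles greater than $4^{-W_j}/2$. Thus $q_{j+1}\ge q_j\sqrt L/2$, and $q_7\ge L^{7/2}/128>L^3$. This is impossible, and the claim is proved.

Fix such $j$ and $e$, and write $W=W_j$. Then $L\lesssim W\le L/256$. Rotate $C$ and $\cP$ so that $e$ is horizontal and at the bottom.

\subsubsection*{Removal of the short sides}
Let $\Pi\supset\Pi_0$ be the intersection of the half-planes that contain $\Pi_0$ and are bounded by the lines of the sides in $\cE_{j+1}$. Every point of $\partial\Pi_0$ is within $\delta=L^32^{-16W}$ of one of these lines, and each line is at distance at least $1$ from the origin. Therefore
\begin{equation}\label{sand2}
\Pi_0\subset\Pi\subset(1-\delta)^{-1}\Pi_0 .
\end{equation}
In particular, $B(0,1)\subset\Pi\subset B(0,5)$.

Dilate $\cP$ to a periodic set $\cP'$ of density $\rho=c_02^{14W}$. The dilation factor exceeds $2$, so all sets $z+\lambda C$ with $\lambda\le2$ have discrepancy at most $D$ with respect to $\cP'$. By \eqref{sand1} and \eqref{sand2}, each $z+\lambda\Pi$ with $\lambda\le1$ lies between two such sets, whose areas differ by $O(\delta+2^{-L/3})=o(1/\rho)$. Hence
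\begin{equation}\label{transfer}
D(\cP',\Pi)\le D+1 .
\end{equation}

\subsubsection*{Choice of the scales}
We apply Theorem~\ref{t2} to $\cP'$ and $\Pi$. Here $\kappa=2^{-7W}$, and $2^{-W}\le w_s\le10$ for all $s$, because every flat arc contains $e$. Thus (G1) holds for all $s\in(W,5W]$.

An integer $s\in(W,5W]$ violating (G2) lies within $O(\log L)$ of an occupied integer or of an endpoint of this interval. So there are only $O(\sqrt L\log L)$ such integers.

Finally, put $\beta_s=\log_2w_s+s/2$. Call $s\in(W,5W]$ a \emph{record} if $\beta_s\ge\beta_{s'}$ for all $W<s'<s$. Since $w_s$ is nonincreasing, $\beta_{s+1}-\beta_s\le1/2$. On the other hand, $\beta_{5W}-\beta_{W+1}\ge W-5$. Hence there are at least $2W-10$ records, and any two of them satisfy (G3).

The set $\cG$ of records satisfying (G2) therefore has at least $W$ elements. Theorem~\ref{t2} and \eqref{transfer} give $D+1\gtrsim W\gtrsim L$. Since $D\ge1$, the theorem follows.
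\end{proof}

\section{Discussion}

\subsection{Sharpness}
No bound of larger order can hold for all convex bodies.

\begin{corollary}
For $N\ge2$,
\[
\inf_{|C|=1}\ \inf_{\#\cP=N}D(\cP,C)\asymp\log N .
\]
\end{corollary}

\begin{proof}
The lower bound is Theorem~\ref{t3}. For the upper bound, let $C$ be the axis-parallel unit square. The integer grid cuts each $z+\lambda C$ into at most four rectangles. The van der Corput set of $N$ points has discrepancy $O(\log N)$ for axis-parallel rectangles \cite[Ch.~2]{Ma}.
\end{proof}

Thus, up to an absolute factor and for each $N$, no convex body of unit area admits a more uniform distribution of points than the square does.

\subsection{Scope of the method}
The constant produced by the proof is very small, and we have not tried to optimize it. The argument is planar. Both Lemma~\ref{l-caps} and the estimates \eqref{cl2} rely on the ordering of the boundary by slope, and we make no claim in higher dimensions.

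\end{document}
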